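\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Gf}{G^{\mathrm{flat}}}
\newcommand{\Ff}{F^{\mathrm{flat}}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{The arctic surface of boxed solid partitions is not an octahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

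\begin{document}

\begin{abstract}
We study uniformly random boxed solid partitions, or equivalently the rhombohedral tilings of a rhombic dodecahedron sampled by Linde, Moore and Nordahl in 2001, together with their analogues in higher dimension. We prove that these tilings have macroscopic frozen regions with a deterministic limit, and we find the large deviation rate for a frozen point to melt. As an application, we show that the frozen regions have strictly smaller volume than the arctic octahedron conjecture predicts. The conjecture is therefore false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Boxed solid partitions}
A \emph{boxed plane partition} of side $n$ is an $n\times n$ array with entries in $\{0,\dots,n\}$ that weakly decreases along rows and columns. These arrays encode the lozenge tilings of a regular hexagon. A large uniformly random tiling is frozen in the six corners of the hexagon and disordered within the inscribed circle. This \emph{arctic circle phenomenon} was found for domino tilings in \cite{JPS} and for the hexagon in \cite{CLP}, and planar dimer models now have a detailed theory, see \cite{CKP,KO}.

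This paper treats the same model in dimension $d\ge3$. Write $[n]=\{0,\dots,n-1\}$. A \emph{diagram} is a finite subset of $\Z_{\ge0}^D$ that is downward closed in the coordinatewise order. Let $\pi:[n]^d\to\{0,\dots,n\}$ be chosen uniformly among the maps that weakly decrease in each coordinate, and let $\P$ denote its law. We associate with $\pi$ the diagram $\Lambda$ and its \emph{slices} $\Lambda_1\supset\dots\supset\Lambda_n$,
\begin{equation}\label{model}
\Lambda=\{(x,j): 0\le j<\pi(x)\}\subset[n]^{d+1},\qquad \Lambda_j=\{x\in[n]^d:\pi(x)\ge j\}.
\end{equation}
The graph of $\pi$, completed to a stepped surface and projected along $\one=(1,\dots,1)$, is a tiling of a $d$-dimensional zonotope by $(d+1)n^d$ rhombohedra of $d+1$ types. When $d=3$ one calls $\pi$ a \emph{boxed solid partition}, and the zonotope is a rhombic dodecahedron.

The last slice $\Lambda_n=\{\pi=n\}$ is the part of the surface that lies on the top facet of the box. In the tiling it is a cluster of tiles of one type attached to a corner of the zonotope. Each of the $2(d+1)$ facets gives such a cluster, and by symmetry they all have the same law. These clusters are the \emph{frozen regions}, and their inner boundaries form the \emph{arctic surface}.

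Linde, Moore and Nordahl \cite{LMN} sampled the model for $d=3$. They saw eight frozen regions and, to their surprise, an arctic surface that looked like the inscribed regular octahedron. Widom, Mosseri, Destainville and Bailly \cite{WMDB} supported this \emph{arctic octahedron conjecture} with Monte Carlo estimates of the entropy. In the notation \eqref{model}, the conjectured picture is
\begin{equation}\label{conj}
\Lambda/n\to\{x\in[0,1]^4: x_1+\dots+x_4\le2\},\qquad \Lambda_n/n\to\{x\in[0,1]^3: x_1+x_2+x_3\le1\}.
\end{equation}
It implies that one third of the tiles are frozen, and that the entropy per tile with free boundary is $3/2$ times the entropy per tile in the box.

We prove that the frozen regions exist and converge (Theorem \ref{TLLN}), determine the speeds of their two tails and the rate of the slower one (Theorem \ref{TLDP}), and show that both statements in \eqref{conj} are false (Theorem \ref{TOct}).

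The closest earlier work is the variational principle for the bulk, with a strictly convex surface tension, due to Sheffield \cite{She} and, for this model, Lammers \cite{Lam}. We use it as an input. It cannot by itself produce frozen regions, because a change in $o(n)$ slices does not affect the limit shape. In the plane, the extreme path has been located beyond the dimer case for the ice model \cite{Agg} and, with a large deviation principle, for the domain-wall six-vertex model with $a,b\le c$ \cite{Edge}. Those models have exact formulas, and none is known for boxed solid partitions. A different three-dimensional tiling model, with its own variational principle, is studied in \cite{CSW}. To our knowledge, neither the existence of macroscopic frozen regions for $d\ge3$ nor the status of \eqref{conj} had been established.

\subsection{Main results}
Throughout, $d\ge3$ is fixed.

\subsubsection{Basics from the variational principle}
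A \emph{shape} is a compact, downward closed subset of $[0,2]^D$. We identify shapes that differ by a null set and write $|\cdot|$ for Lebesgue measure. With the distance $|G\sd G'|$, the shapes form a compact metric space. For a diagram $\Gamma\subset[2n]^D$, let $\Gamma/n$ be the union of the cubes $n^{-1}(x+[0,1]^D)$ over $x\in\Gamma$, and let $A(\Gamma)$ be the number of diagrams contained in $\Gamma$.

For a shape $G$ put $\widehat G=G\cup(\R^D\setminus(0,\infty)^D)$. Its boundary $\partial\widehat G\subset[0,\infty)^D$ is a Lipschitz hypersurface, whose outer unit normal $\nu$ has nonnegative coordinates. The next statement is the variational principle for the boundary conditions of a box. It is due to \cite{CKP} for $D=3$, and to \cite[Chapters 7 and 8]{She} and \cite{Lam} in general.

\begin{theorem}\label{TVar}
Let $D\ge3$. There is a continuous, concave, symmetric function $\sigma_D:[0,\infty)^D\to[0,\infty)$, homogeneous of degree one and zero on the boundary of the orthant, with the following properties.
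\begin{enumerate}
\item[(a)] For a shape $G$, let $N_n(G,\delta)$ count the diagrams $\Gamma\subset[2n]^D$ with $|(\Gamma/n)\sd G|<\delta$. Then
\[
\lim_{\delta\to0}\liminf_{n\to\infty}\frac{\log N_n(G,\delta)}{n^{D-1}}
=\lim_{\delta\to0}\limsup_{n\to\infty}\frac{\log N_n(G,\delta)}{n^{D-1}}
=\Ent_D(G):=\int_{\partial\widehat G}\sigma_D(\nu)\,d\mathcal H^{D-1}.
\]
\item[(b)] $\sigma_D$ is strictly concave on the open simplex $\{a\in(0,\infty)^D:a_1+\dots+a_D=1\}$.
\end{enumerate}
\end{theorem}

The cited papers describe $\partial\widehat G$ by its height function in the direction $\one$. On the simplex, $\sigma_D$ is minus their surface tension, that is, the entropy per tile as a function of the tile frequencies. We extend it by homogeneity and set $h_D=\sigma_D(\one)$.

Part (a) implies that $\Ent_D$ is upper semicontinuous. The function $\sigma_D$ is superadditive and nonnegative, hence nondecreasing in each variable. Applying (b) along the open segment between $a$ and $b$ gives
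\begin{equation}\label{strict}
\sigma_D(a+b)>\sigma_D(a)+\sigma_D(b)\quad\text{if $a,b\in[0,\infty)^D$ are not proportional and $a+b\in(0,\infty)^D$.}
\end{equation}
For a shape $K$ define
\[
S_D(K)=\max\{\Ent_D(G): G\subset K\}.
\]
Since $\sigma_D$ is not strictly concave on the closed simplex, the following lemma needs an argument. It is proved in Section \ref{S62}.

\begin{lemma}\label{LUnique}
For every shape $K$, exactly one shape $G\subset K$ satisfies $\Ent_D(G)=S_D(K)$.
\end{lemma}

Let $G^*$ be the maximizer for $K=[0,1]^{d+1}$, and put
\begin{equation}\label{defF}
E=\Ent_{d+1}(G^*),\qquad G^*_t=\{x\in[0,1]^d:(x,t)\in G^*\},\qquad F=\bigcap_{t<1}G^*_t .
\end{equation}
We will see that $G^*$ is the limit of $\Lambda/n$ and that $E=\lim n^{-d}\log A([n]^{d+1})$. The shape $F$ is the edge of the limit shape. At this point it could be a null set.

\subsubsection{Law of large numbers}
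Our first result says that the last slice sticks to this edge. It is proved in Section \ref{S42}.

\begin{theorem}\label{TLLN}
The shape $F$ has nonempty interior, and
\begin{equation}\label{sumrule}
\Ent_d(F)=S_d(F)=\frac{d}{d+1}\,E .
\end{equation}
For each $\e>0$ there is $c>0$ such that $\P(|(\Lambda_n/n)\sd F|\ge\e)\le e^{-cn^{d-1}}$ for all large $n$.
\end{theorem}

\begin{remark}
Identity \eqref{sumrule} expresses the entropy of the whole system through the arctic surface alone. For $d=3$ its left side is a lozenge tiling entropy, whose integrand $\sigma_3$ is explicit \cite{CKP}.
\end{remark}

\subsubsection{Large deviations}
For $x\in(0,1)^d$ let $F_x=F\setminus(x+(0,\infty)^d)$. The next theorem is proved in Section \ref{S41}.

\begin{theorem}\label{TLDP}
Let $x\in(0,1)^d$.
\begin{enumerate}
\item[(a)] If $x\notin F$, there is $\delta>0$ such that $\P\big(\pi(\lfloor nx\rfloor)\ge(1-\delta)n\big)\le e^{-\delta n^d}$ for all large $n$.
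\item[(b)] If $x$ is in the interior of $F$, then $J(x):=S_d(F)-S_d(F_x)$ is strictly positive, and
\[
\lim_{n\to\infty}\frac1{n^{d-1}}\log\P\big(\pi(\lfloor nx\rfloor)<n\big)=-J(x).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The two speeds differ because a frozen point can melt through the retreat of one slice, while freezing a point outside $F$ displaces order $n$ slices.
\end{remark}

\subsubsection{The arctic octahedron}
In dimension $d$, the shapes in \eqref{conj} become
\[
\Gf=\Big\{x\in[0,1]^{d+1}:\sum_i x_i\le\tfrac{d+1}2\Big\},\qquad \Ff=\Big\{x\in[0,1]^{d}:\sum_i x_i\le\tfrac{d-1}2\Big\}.
\]
The following theorem is proved in Section \ref{S5}.

\begin{theorem}\label{TOct}
For every $d\ge3$ we have
\[
E>\Ent_{d+1}(\Gf)=h_{d+1}\big(1-2|\Ff|\big)\qquad\text{and}\qquad 0<|F|<|\Ff|.
\]
In particular, for $d=3$ both statements in \eqref{conj} fail. The limiting fraction $2|F|$ of tiles in the frozen regions lies strictly between $0$ and $1/3$, and $h_4/E<3/2$.
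\end{theorem}

\begin{remark}
For $d=3$ the entropy per tile is $E/4$ in the box. With free boundary it is $h_4/4$, the maximum of $\sigma_4$ on the simplex. Thus $h_4/E$ is the ratio predicted in \cite{WMDB} to equal $3/2$. Our inequalities do not measure the discrepancy, which the simulations suggest is small. We do not obtain a formula for $F$, and we do not study frozen patches that are detached from the corners.
\end{remark}

\subsubsection{Ideas behind the proof}
We follow the strategy of Das and Dimitrov \cite{DD} for the rightmost particle of a discrete $\beta$-ensemble. Their particles lie on different shifted lattices and cannot be relabeled. They therefore compare configurations through a few-to-one map that moves the extreme particle and shifts a block of its neighbors. A large deviation estimate at a higher speed keeps the other particles in equilibrium, and the rate is measured from the value of the effective potential at the edge of the support.

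Here the particles are the slices, the extreme particle is $\Lambda_n$, and $-\Ent_d$ takes the place of the effective potential. Deleting the last slice shows that a given value of $\Lambda_n$ has probability at most the reciprocal of the gain in the partition function from one more slice. Such ratios go back to Johansson \cite{Joh}, and adding an extreme path is also the basis of the tangent method \cite{CS,Agg}.

The main task is to bound this gain from below. Adding one slice is of no use, since it must fit inside the previous last slice, which we do not yet control. We add a block of $\delta n$ slices instead. Independent slices are not nested, but they become so when the $j$-th one is shifted by $(j-1)\ell$ along the diagonal, for a large constant $\ell$. This map loses little entropy. Log-concavity then passes from the block to one slice.

The outcome is \eqref{sumrule}: the extreme slice has the full entropy of a free surface of one dimension less. In the flat picture all slices are equally crowded, and crowding strictly lowers the entropy. These two facts are incompatible, which gives Theorem \ref{TOct}.

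\subsection{Outline and notation}
Section \ref{S2} controls the bulk at speed $n^d$. Section \ref{S3} constructs the shift map and computes the gain from one slice. Section \ref{S4} proves Theorems \ref{TLLN} and \ref{TLDP}, and Section \ref{S5} proves Theorem \ref{TOct}. Two technical lemmas are proved in Section \ref{S6}.

We drop the dimension from $\sigma_D$, $\Ent_D$ and $S_D$ when it is clear. For vectors, $p<p'$ means strict inequality in every coordinate. Constants may depend on $d$ and on previously fixed parameters, but not on $n$.

\section{Global large deviation estimate}\label{S2}
In this section we show that all slices, except possibly the last $o(n)$, are in equilibrium at speed $n^d$. The statement is Proposition \ref{PGlobal}.

\subsection{Assumptions and counting estimates}
We need to vary the sides of the box slightly.

\begin{definition}\label{DBox}
Fix integers $n_1,\dots,n_d,m$ that depend on $n$ and equal $n+O(1)$. Put $Q=[n_1]\times\dots\times[n_d]$ and $\Omega(k)=A(Q\times[k])$. Thus $\Omega(k)$ counts the chains of diagrams $Q\supset\Lambda_1\supset\dots\supset\Lambda_k$. We write $\P_k$ and $\Ex_k$ for the uniform measure on these chains and its expectation, and $\Lambda\subset Q\times[k]$ for the diagram with slices $\Lambda_j$.
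\end{definition}

A diagram in $[N]^D$, $D\ge2$, is determined by $N^{D-2}$ planar sections, each with at most $\binom{2N}{N}$ possibilities. Hence
\begin{equation}\label{crude}
A([N]^D)\le4^{N^{D-1}}.
\end{equation}
For an integer $s\ge0$ and a diagram $\Gamma\subset\Z_{\ge0}^D$ define the \emph{shift}
\[
T^s\Gamma=\{x\in\Z_{\ge0}^D:x+s\one\in\Gamma\}.
\]
It is a diagram contained in $\Gamma$. The map $T^s$ preserves inclusions, and $T^sT^{s'}=T^{s+s'}$. One recovers $\Gamma$ from $T^s\Gamma$ and the $Ds$ sections $\Gamma\cap\{x_i=j\}$ with $j<s$. By \eqref{crude}, for $D\ge3$,
\begin{equation}\label{fiber}
\text{$T^s$ is at most $4^{Ds(2n)^{D-2}}$-to-one on the diagrams in $[2n]^D$.}
\end{equation}
The next lemma is proved in Section \ref{S61}.

\begin{lemma}\label{LCount}
Let $D\ge3$, let $K\subset[0,2]^D$ be a shape and let $\e>0$. There is $\eta>0$ such that the following hold for all large $n$.
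\begin{enumerate}
\item[(a)] At most $\exp(n^{D-1}(S(K)+\e))$ diagrams $\Gamma\subset[2n]^D$ satisfy $|(\Gamma/n)\setminus K|<\eta$.
\item[(b)] If $\Gamma\subset[2n]^D$ is a diagram with $|K\setminus(\Gamma/n)|<\eta$, then $A(\Gamma)\ge\exp(n^{D-1}(S(K)-\e))$.
\end{enumerate}
In particular, $\Gamma_n/n\to K$ implies $n^{-(D-1)}\log A(\Gamma_n)\to S(K)$.
\end{lemma}

\subsection{The estimate}

\begin{proposition}\label{PGlobal}
In the setting of Definition \ref{DBox}, let $\e>0$. Each event below has $\P_m$-probability at least $1-e^{-cn^d}$, for some $c>0$ and all large $n$.
\begin{enumerate}
\item[(a)] $|(\Lambda/n)\sd G^*|<\e$.
\item[(b)] $|(\Lambda_j/n)\setminus F|<\e$ for all $j\ge m-\delta n$, where $\delta>0$ is sufficiently small in terms of $\e$.
\item[(c)] $|F\setminus(\Lambda_j/n)|<\e$ for all $j\le m-\delta n$, where $\delta\in(0,1)$ is arbitrary and fixed.
\end{enumerate}
\end{proposition}

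\begin{proof}
The shapes in $[0,1]^{d+1}$ at distance at least $\e/2$ from $G^*$ form a compact set. By Lemma \ref{LUnique} and upper semicontinuity, $\Ent\le E-4c$ on this set for some $c>0$. Cover it by finitely many open balls, each containing at most $\exp(n^d(E-3c))$ rescaled diagrams for large $n$. This is possible by Theorem \ref{TVar}(a). Since $\Lambda/n$ is within $O(1/n)$ of a shape in $[0,1]^{d+1}$, every $\Lambda$ violating (a) lies in one of these balls when $n$ is large. Lemma \ref{LCount} gives $\Omega(m)\ge\exp(n^d(E-c))$, and (a) follows.

For (b), take $\delta$ so small that $|G^*_{1-3\delta}\setminus F|<\e/2$. Let $j\ge m-\delta n$ and $t\in[1-3\delta,1-2\delta]$. For large $n$ the section of $\Lambda/n$ at height $t$ contains $\Lambda_j/n$, while $G^*_t\subset G^*_{1-3\delta}$. Integrating over $t$ gives
\[
\delta\,|(\Lambda_j/n)\setminus G^*_{1-3\delta}|\le|(\Lambda/n)\sd G^*|.
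\]
Likewise, if $j\le m-\delta n$ and $t\in[1-\delta/2,1)$, the section of $\Lambda/n$ is contained in $\Lambda_j/n$ and $G_t^*\supset F$. Hence $(\delta/2)|F\setminus(\Lambda_j/n)|\le|(\Lambda/n)\sd G^*|$. Now (b) and (c) follow from (a), applied with $\e\delta/2$ in place of $\e$.
\end{proof}

\section{The gain from one slice}\label{S3}
We continue with Definition \ref{DBox}. The goal of this section is the following result.

\begin{proposition}\label{PRatio}
We have $\Ent(F)=S(F)$, and
\begin{equation}\label{ratio}
\lim_{n\to\infty}\frac1{n^{d-1}}\log\frac{\Omega(m)}{\Omega(m-1)}=S(F).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{PRatio}}
We use two lemmas, proved in Section \ref{S32}. The first says that a thin block of slices can be stacked at almost no cost. The second is the log-concavity of the order polynomial, which is known, see \cite{CPP}.

\begin{lemma}\label{LStack}
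For every $\e>0$ there is $\delta>0$ such that the following holds for all large $n$. If $\Gamma\subset[2n]^d$ is a diagram and $1\le k\le\delta n$, then the number of chains of diagrams $\Gamma\supset\Gamma_1\supset\dots\supset\Gamma_k$ is at least $\big(A(\Gamma)e^{-\e n^{d-1}}\big)^k$.
\end{lemma}

\begin{lemma}\label{LConcave}
The ratio $\Omega(k)/\Omega(k-1)$ is nonincreasing in $k\ge1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PRatio}]
Fix $\e\in(0,1)$, and let $\eta$ be as in Lemma \ref{LCount} for $K=F$. The proof has three steps, and $n$ is large in each of them.

\step{1} We prove the upper bound in \eqref{ratio}. Summing over the last slice gives
\[
\Omega(m)/\Omega(m-1)=\Ex_{m-1}\big[A(\Lambda_{m-1})\big].
\]
By Proposition \ref{PGlobal}(b), applied with $m-1$ in place of $m$, we have $|(\Lambda_{m-1}/n)\setminus F|<\eta$ outside an event of probability $e^{-cn^d}$. Lemma \ref{LCount}(a) and \eqref{crude} bound the expectation by
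\[
e^{n^{d-1}(S(F)+\e)}+e^{-cn^d}4^{(2n)^{d-1}}.
\]
The second term tends to zero and $S(F)\ge0$, so the upper limit in \eqref{ratio} is at most $S(F)$.

\step{2} We prove the lower bound. Let $\delta$ be as in Lemma \ref{LStack}, and put $k=\lfloor\delta n/2\rfloor$ and $r=\lfloor\e k\rfloor$. We will delete $r$ slices and add $k+r$ new ones.

Call a chain $(\Lambda_1,\dots,\Lambda_{m-r})$ \emph{good} if $|F\setminus(\Lambda_{m-r}/n)|<\eta$. By Proposition \ref{PGlobal}(c), at least half of the chains of length $m$ begin with a good chain. By \eqref{crude}, there are then at least $\frac12\Omega(m)4^{-r(2n)^{d-1}}$ good chains. Lemma \ref{LCount}(b) and Lemma \ref{LStack} show that each of them extends to a chain of length $m+k$ in at least $\exp((k+r)n^{d-1}(S(F)-2\e))$ ways. Therefore
\[
\log\frac{\Omega(m+k)}{\Omega(m)}\ge kn^{d-1}\big(S(F)-4\e-2^d\e\big)-1.
\]
By Lemma \ref{LConcave}, the left side is at most $k\log(\Omega(m)/\Omega(m-1))$. As $\e$ is arbitrary, \eqref{ratio} follows.

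\step{3} We prove that $\Ent(F)\ge S(F)$, the reverse inequality being trivial. By Theorem \ref{TVar}(a), we may decrease $\eta$ so that $N_n(F,2\eta)\le\exp(n^{d-1}(\Ent(F)+\e))$. Take $\delta$ from Proposition \ref{PGlobal}(b) for this $\eta$, and now put $k=\lfloor\delta n/2\rfloor$. By Proposition \ref{PGlobal}(b) and (c), with probability at least $1/2$,
\[
|(\Lambda_j/n)\sd F|<2\eta\ \text{ for } m-2k<j\le m-k,\qquad |(\Lambda_j/n)\setminus F|<\eta\ \text{ for } m-k<j\le m.
\]
Count the chains in this event by choosing the first $m-2k$ slices and then each remaining slice separately. With Lemma \ref{LCount}(a), this gives
\[
\tfrac12\Omega(m)\le\Omega(m-2k)\exp\big(kn^{d-1}(\Ent(F)+S(F)+2\e)\big).
\]
On the other hand, Lemma \ref{LConcave} and \eqref{ratio} give
\[
\Omega(m)/\Omega(m-2k)\ge\exp\big(2kn^{d-1}(S(F)-o(1))\big).
\]
Hence $2S(F)\le\Ent(F)+S(F)+2\e$, and we let $\e\to0$.
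\end{proof}

\subsection{Proofs of Lemmas \ref{LStack} and \ref{LConcave}}\label{S32}

\begin{proof}[Proof of Lemma \ref{LStack}]
Fix an integer $\ell$, to be chosen below. Call two diagrams $X,X'\subset\Gamma$ \emph{equivalent} if they contain the same points of $\ell\Z^d$. By \eqref{crude} there are at most $4^{\lceil2n/\ell\rceil^{d-1}}$ classes, so some class $\mathcal C$ has at least $A(\Gamma)4^{-\lceil2n/\ell\rceil^{d-1}}$ members.

We claim that $T^\ell X'\subset X$ whenever $X,X'\in\mathcal C$. Suppose that $x+\ell\one\in X'$, and pick $y\in\ell\Z^d$ with $x\le y\le x+\ell\one$. Then $y\in X'$, so $y\in X$, and so $x\in X$.

It follows that
\[
(X_1,\dots,X_k)\longmapsto\big(X_1,\,T^\ell X_2,\,T^{2\ell}X_3,\,\dots,\,T^{(k-1)\ell}X_k\big)
\]
maps $\mathcal C^k$ into the set of chains in $\Gamma$. By \eqref{fiber}, each chain has at most $\big(4^{dk\ell(2n)^{d-2}}\big)^k$ preimages. The number of chains is thus at least
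\[
\Big(A(\Gamma)\,4^{-\lceil2n/\ell\rceil^{d-1}-dk\ell(2n)^{d-2}}\Big)^k .
\]
It remains to take $\ell$ large in terms of $\e$, and then $\delta$ small in terms of $\e$ and $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LConcave}]
Daykin's inequality \cite{Day} states that $|\mathcal A||\mathcal B|\le|\mathcal A\vee\mathcal B||\mathcal A\wedge\mathcal B|$ for subsets of a finite distributive lattice, where $|\cdot|$ is now cardinality. Let $\mathcal A$ be the lattice of weakly decreasing maps $Q\to\{0,\dots,k+1\}$, and let $\mathcal B$ consist of those with values in $\{1,\dots,k\}$. Maps in $\mathcal A\vee\mathcal B$ take values in $\{1,\dots,k+1\}$, and maps in $\mathcal A\wedge\mathcal B$ take values in $\{0,\dots,k\}$. Hence $\Omega(k+1)\Omega(k-1)\le\Omega(k)^2$.
\end{proof}

\section{Tail estimates for the last slice}\label{S4}

\subsection{Proof of Theorem \ref{TLDP}}\label{S41}
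We begin with (a). Since $x\notin F$ and $G^*$ is closed, there are $t<1$ and $\eta>0$ such that $x-\eta\one>0$ and $(x-\eta\one,t)\notin G^*$. The box with opposite corners $(x-\eta\one,t)$ and $(x,(1+t)/2)$ is then disjoint from $G^*$. If $\pi(\lfloor nx\rfloor)\ge(1+t)n/2$, this box lies in $\Lambda/n$. So (a) follows from Proposition \ref{PGlobal}(a).

We prove (b) for all boxes in Definition \ref{DBox}, in three steps. Put $z=\lfloor nx\rfloor$. Deleting the last slice gives the identity
\begin{equation}\label{onept}
\P_m(z\notin\Lambda_m)=\frac{\Omega(m-1)}{\Omega(m)}\;\Ex_{m-1}\big[A(\Gamma)\big],\qquad\text{where }\Gamma=\Lambda_{m-1}\setminus(z+\Z_{\ge0}^d).
\end{equation}
Fix $\e>0$, and let $\eta$ be as in Lemma \ref{LCount} for $K=F_x$.

\step{1} We show that $J(x)>0$. By Proposition \ref{PRatio} and Lemma \ref{LUnique}, $F$ is the only maximizer of $\Ent$ among the shapes contained in $F$. As $x$ is an interior point, $|F\setminus F_x|>0$. The maximizer inside $F_x$ therefore differs from $F$, and $S(F_x)<S(F)$.

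\step{2} We prove the upper bound. By Proposition \ref{PGlobal}(b), we have $|(\Lambda_{m-1}/n)\setminus F|<\eta/2$ outside an event of probability $e^{-cn^d}$. For large $n$ this implies $|(\Gamma/n)\setminus F_x|<\eta$. Lemma \ref{LCount}(a) and \eqref{crude} give
\[
\Ex_{m-1}[A(\Gamma)]\le e^{n^{d-1}(S(F_x)+\e)}+o(1).
\]
Combining this with \eqref{ratio} and \eqref{onept}, we obtain
\begin{equation}\label{upper}
\limsup_{n\to\infty}n^{-(d-1)}\log\P_m(z\notin\Lambda_m)\le-J(x).
\end{equation}
Given $\e'>0$, choose finitely many interior points $x^{(i)}$ of $F$ such that the boxes $[0,x^{(i)}]$ cover $F$ up to measure less than $\e'$. If $\lfloor nx^{(i)}\rfloor\in\Lambda_m$ for all $i$, then $\Lambda_m/n$ contains these boxes. By \eqref{upper} and Step 1, there is $c>0$ such that for large $n$,
\begin{equation}\label{inner}
\P_m\big(|F\setminus(\Lambda_m/n)|\ge\e'\big)\le e^{-cn^{d-1}}.
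\end{equation}

\step{3} We prove the lower bound. Apply \eqref{inner} with $m-1$ in place of $m$ and $\e'=\eta/2$. For large $n$, we have $|F_x\setminus(\Gamma/n)|<\eta$ with probability at least $1/2$. Lemma \ref{LCount}(b) gives
\[
\Ex_{m-1}[A(\Gamma)]\ge\tfrac12e^{n^{d-1}(S(F_x)-\e)}.
\]
Together with \eqref{ratio} and \eqref{onept}, this matches \eqref{upper}. \qed

\subsection{Proof of Theorem \ref{TLLN}}\label{S42}
Put $a_n=\log A([n]^{d+1})$. Lemma \ref{LCount} gives $a_n/n^d\to E$. We pass from $[n]^{d+1}$ to $[n+1]^{d+1}$ by lengthening one side at a time. After a permutation of coordinates, each of the $d+1$ steps multiplies the count by a ratio of the form \eqref{ratio}. Therefore
\[
a_{n+1}-a_n=(d+1)n^{d-1}\big(S(F)+o(1)\big).
\]
Summing over $n$ gives $E=\frac{d+1}{d}S(F)$. With Proposition \ref{PRatio}, this proves \eqref{sumrule}.

Some level set of $x_1+\dots+x_{d+1}$ in $[n]^{d+1}$ has at least $n^d/(d+1)$ points, and different subsets of it generate different diagrams. Hence $E>0$ and $\Ent(F)>0$. Thus $F$ is not a null set and, being downward closed, it has nonempty interior. The probability bound follows from \eqref{inner} and Proposition \ref{PGlobal}(b). \qed

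\section{Application to the arctic octahedron}\label{S5}
In this section we prove Theorem \ref{TOct}. We first record a bound for shapes $G\subset[0,1]^D$. Outside the open unit cube, $\partial\widehat G$ lies in the hyperplanes $\{x_i=0\}$ and $\{x_i=1\}$, which carry no entropy. Jensen's inequality therefore gives
\begin{equation}\label{jensen}
\Ent_D(G)\le\sigma_D(\mathbf n(G)),\qquad\text{where }\mathbf n(G)=\int_{\partial\widehat G\cap(0,1)^D}\nu\,d\mathcal H^{D-1},
\end{equation}
with equality if $\nu$ is constant in the open cube. By the divergence theorem,
\begin{equation}\label{flux}
\mathbf n_i(G)=\lim_{t\downarrow0}\mathcal H^{D-1}(G\cap\{x_i=t\})-\lim_{t\uparrow1}\mathcal H^{D-1}(G\cap\{x_i=t\}).
\end{equation}
We also need the fact that crowding lowers the entropy.

\begin{lemma}\label{LCrowd}
For $d\ge3$ we have $h_{d+1}<h_d$.
\end{lemma}

\begin{proof}
Let $\Delta=\{x\in[0,1]^d:\sum_i x_i\le1\}$. If $G\subset\Delta$, then $\mathbf n_i(G)\le1/(d-1)!$ by \eqref{flux}. So \eqref{jensen} and the monotonicity of $\sigma_d$ give $S_d(\Delta)\le h_d/(d-1)!$. By Lemma \ref{LCount}, the diagrams $\Delta_N=\{x\in\Z_{\ge0}^d:\sum_i x_i<N\}$ satisfy
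\[
\log A(\Delta_N)\le(h_d+o(1))\,N^{d-1}/(d-1)!.
\]
The diagram $\Gamma_n=\{x\in\Z_{\ge0}^{d+1}:x_1+\dots+x_d+2x_{d+1}<n\}$ has slices $\Delta_n,\Delta_{n-2},\dots$. Ignoring the nesting of the slices, we get
\[
\log A(\Gamma_n)\le\sum_{0\le j<n/2}\log A(\Delta_{n-2j})\le(h_d+o(1))\frac{n^d}{2\cdot d!}.
\]
On the other hand, $\Gamma_n/n$ converges to a simplex $K$ with one slanted face, and $\mathbf n(K)=(1,\dots,1,2)/(2\cdot d!)$. Lemma \ref{LCount} and the equality case of \eqref{jensen} give
\[
\log A(\Gamma_n)\ge\big(\sigma_{d+1}(1,\dots,1,2)-o(1)\big)\frac{n^d}{2\cdot d!}.
\]
Thus $\sigma_{d+1}(1,\dots,1,2)\le h_d$. Finally, \eqref{strict} with $a=\one$ and $b=(0,\dots,0,1)$ shows that $\sigma_{d+1}(1,\dots,1,2)>h_{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TOct}]
The proof has three steps.

\step{1} We compute the entropies of the flat shapes. Let $M_D$ be the density of a sum of $D$ independent uniform variables on $[0,1]$, and put
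\[
w=M_{d+1}\big(\tfrac{d+1}2\big)=1-2|\Ff|,\qquad w'=M_d\big(\tfrac{d-1}2\big).
\]
By \eqref{flux}, $\mathbf n(\Gf)=w\one$ and $\mathbf n(\Ff)=w'\one$. Hence
\[
\Ent_{d+1}(\Gf)=h_{d+1}w,\qquad \Ent_d(\Ff)=h_dw'.
\]
The standard recursion $d\,M_{d+1}(s)=sM_d(s)+(d+1-s)M_d(s-1)$ at $s=(d+1)/2$, and the symmetry of $M_d$ about $d/2$, give $d\,w=(d+1)w'$. For $d=3$ we have $w=2/3$, $w'=1/2$ and $|\Ff|=1/6$.

\step{2} We show that $E>h_{d+1}w$. Otherwise $\Gf$ is a maximizer in the unit cube. Then $G^*=\Gf$ by Lemma \ref{LUnique}, and $F=\Ff$ by \eqref{defF}. Identity \eqref{sumrule} becomes
\[
h_{d+1}w=E=\frac{d+1}{d}\,h_dw'=h_dw,
\]
which contradicts Lemma \ref{LCrowd}.

\step{3} We bound $|F|$. The entropy of a shape in the unit cube is preserved by permuting coordinates, and by taking the complement in the cube and reflecting through the center. By uniqueness, $G^*$ is invariant under these maps. The two limits in \eqref{flux} for $G^*$ are therefore $1-|F|$ and $|F|$, for every $i$. By \eqref{jensen} and Step 2,
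\[
h_{d+1}\big(1-2|\Ff|\big)<E\le h_{d+1}\big(1-2|F|\big).
\]
Hence $|F|<|\Ff|$, and $|F|>0$ by Theorem \ref{TLLN}.

By Proposition \ref{PGlobal}(a) and Theorem \ref{TLLN}, the limits of $\Lambda/n$ and $\Lambda_n/n$ are $G^*\ne\Gf$ and $F\ne\Ff$. The $2(d+1)$ frozen regions each contain about $|F|n^d$ of the $(d+1)n^d$ tiles, so their limiting fraction is $2|F|$.
\end{proof}

\section{Appendix}\label{S6}

\subsection{Proof of Lemma \ref{LCount}}\label{S61}
For (a), use Theorem \ref{TVar}(a) to give each shape $G\subset K$ a radius $\delta_G>0$ such that
\[
N_n(G,\delta_G)\le\exp\big(n^{D-1}(S(K)+\e/2)\big)\quad\text{for large $n$.}
\]
Finitely many of the balls with center $G$ and radius $\delta_G/2$ cover the compact set of shapes contained in $K$. Let $\eta$ be the least of these finitely many radii. If $|(\Gamma/n)\setminus K|<\eta$, then $\Gamma/n$ is within $\eta$ of the shape $(\Gamma/n)\cap K$. So $\Gamma$ is counted by one of the finitely many $N_n(G,\delta_G)$, and (a) follows.

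For (b), let $G\subset K$ satisfy $\Ent(G)=S(K)$. Fix a small $\rho>0$, and put $\eta=\rho^D/2$ and $s=\lceil\rho n\rceil$. By Theorem \ref{TVar}(a), for large $n$ at least $\exp(n^{D-1}(S(K)-\e/2))$ diagrams $X\subset[2n]^D$ satisfy $|(X/n)\sd G|<\eta$. For each of them, $X\setminus\Gamma$ has fewer than $(\rho n)^D$ points.

This forces $T^sX\subset\Gamma$. Indeed, if $x+s\one\in X$ and $x\notin\Gamma$, then the whole cube $x+\{0,\dots,s\}^D$ lies in $X\setminus\Gamma$. If $\rho$ is small, \eqref{fiber} shows that $T^s$ is at most $\exp(\e n^{D-1}/2)$-to-one, and (b) follows. \qed

\subsection{Proof of Lemma \ref{LUnique}}\label{S62}
A maximizer exists by compactness and upper semicontinuity. Suppose that there are two. We reach a contradiction in three steps, using the freedom to average shapes along any positive direction.

\step{1} We derive a constraint on the normals of two maximizers. Let $v>0$ be a unit vector. For a shape $G$, the surface $\partial\widehat G$ is the graph $\{y+f(y)v:y\in v^\perp\}$ of a Lipschitz function $f$. The property of being downward closed is equivalent to $v-\nabla f\in[0,\infty)^D$ almost everywhere, and
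\[
\Ent(G)=\int_{v^\perp}\sigma(v-\nabla f(y))\,dy .
\]
Taking the maximum and minimum of two such functions shows that
\[
\Ent(G\cup G')+\Ent(G\cap G')=\Ent(G)+\Ent(G').
\]
Hence there are distinct \emph{nested} maximizers $G\subset G'$. For any such pair, write $f,f'$ for their functions and $\nu,\nu'$ for their normals.

The function $(f+f')/2$ defines a shape between $G$ and $G'$, which we call their \emph{$v$-average}. By concavity it is also a maximizer, and the concavity inequality is an equality for almost every $y$. By \eqref{strict}, for almost every $y$ the points $p=y+f(y)v$ and $p'=y+f'(y)v$ satisfy
\begin{equation}\label{pair}
\nu(p)=\nu'(p')\qquad\text{or}\qquad \nu(p)+\nu'(p')\text{ has a zero coordinate.}
\end{equation}
Let $U$ be the set of points of $\partial\widehat G$ in the interior of $\widehat{G'}$. It is nonempty and relatively open. For $p\in U$ consider the \emph{cap} $C'(p)=\{p'\in\partial\widehat{G'}:p'>p\}$. Each ray from $p$ in a positive direction meets $\partial\widehat{G'}$ exactly once, and the resulting map from directions to $C'(p)$ is a locally bi-Lipschitz homeomorphism. By Fubini's theorem in $(p,v)$, the alternative \eqref{pair} holds for almost every pair $(p,p')\in\partial\widehat G\times\partial\widehat{G'}$ with $p<p'$.

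\step{2} We show that the pair can be chosen so that $\nu>0$ on a subset of $U$ of positive measure. Consider all distinct nested pairs of maximizers and all $I\subset\{1,\dots,D\}$ such that
\[
U_I=\{p\in U:\nu_j(p)>0\text{ for all }j\in I\}
\]
has positive measure. Choose one with $I$ of largest size, and suppose that some $i$ is not in $I$.

For $p\in U$, a small open cube $p+(0,\rho)^D$ lies in $G'$. Every ray from this cube in the $i$-th coordinate direction leaves $G'$ through $C'(p)$. So the projection of $C'(p)$ along that direction has positive measure, and $\nu'_i>0$ on a subset of $C'(p)$ of positive measure.

By Fubini's theorem there is a direction $v$ such that, for a set of $p\in U_I$ of positive measure, the ray $p+\R_{>0}v$ meets $\partial\widehat{G'}$ at a point $p'$ with $\nu_i'(p')>0$. The midpoints $(p+p')/2$ lie on the boundary of the $v$-average and in the interior of $\widehat{G'}$. At almost all of them, the normal is a combination of $\nu(p)$ and $\nu'(p')$ with positive coefficients. Replacing $G$ by the $v$-average thus enlarges $I$ to $I\cup\{i\}$, a contradiction.

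\step{3} We show that $\partial\widehat G$ contains a hyperplane. By Steps 1 and 2, there is $p\in U$ with $\nu_0:=\nu(p)>0$ such that $\nu'=\nu_0$ almost everywhere on $C'(p)$. A connected open piece of a Lipschitz graph with constant normal is flat. Hence
\[
C'(p)=p+\Sigma,\qquad\text{where }\Sigma=\{u>0:\nu_0\cdot u=\kappa\}\text{ for some }\kappa>0.
\]
Let $\Pi=p+\nu_0^\perp$, and consider the closed set
\[
W=\{q\in\Pi\cap\partial\widehat G:\ q+\Sigma\subset\partial\widehat{G'}\},
\]
which contains $p$. We claim that $q\in W$ implies $q+\Sigma-\Sigma\subset W$.

At every $p'\in q+\Sigma$ the normal $\nu'$ equals $\nu_0$. By \eqref{pair}, for almost every such $p'$ the lower cap $\{p''\in\partial\widehat G:p''<p'\}$ has normal $\nu_0$ almost everywhere. This cap is also a graph over the positive directions, and it contains $q$, so it equals $p'-\Sigma$. Since $\partial\widehat G$ is closed, $q+\Sigma-\Sigma\subset\partial\widehat G$.

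Now let $q'=q+u-u'$ with $u,u'\in\Sigma$. Then $\nu(q')=\nu_0$, and the cap $C'(q')$ contains $q+u$. By \eqref{pair} again, for almost every such $q'$ the cap is flat with normal $\nu_0$, so it equals $q'+\Sigma$. As $W$ is closed, the claim follows.

The set $\Sigma-\Sigma$ is a fixed neighborhood of $0$ in $\nu_0^\perp$, so $W=\Pi$. This contradicts $\partial\widehat G\subset[0,\infty)^D$. \qed

\end{document}
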